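\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\E{\mathbb{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}

\title[Contractive embeddings into Hardy spaces]{Contractive embeddings into Hardy spaces on bounded symmetric domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Hilbert spaces of holomorphic functions attached to the Wallach set embed contractively into the Hardy spaces of critical exponent, and we classify the extremals. The result holds on every irreducible bounded symmetric domain which is not of tube type, in particular on the unit ball of $\C^n$, and on the domains of symmetric and of square matrices. As an application, we find the sharp constant and all maximizers of the Fourier extension inequality for the cones of positive semidefinite real or complex matrices of any size and any rank. The exponents need not be even integers.
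\end{abstract}
\maketitle

\section{Introduction}
The purpose of this paper is to determine the norm and the extremals of the critical Sobolev-type embedding into the Hardy space $H^p$ of a bounded symmetric domain, for real $p>2$; the precise statement is Theorem \ref{main}. This extends to several variables an inequality on the disc which was conjectured by Brevig, Ortega-Cerd\`a, Seip and Zhao \cite{BOSZ} and proved by Llinares \cite{Lli}. As a consequence, we extend Foschi's sharp Strichartz inequalities for the light cones in $\R^{2+1}$ and $\R^{3+1}$ \cite{Fos} to cones of matrices of arbitrary size and rank.

The inequality on the disc states that for $p>2$ and $f=\sum c_kz^k$,
\begin{equation}\label{disc}
\|f\|_{H^p}^2\leqslant \sum_{k=0}^\infty\frac{k!}{(2/p)_k}|c_k|^2,
\end{equation}
where $(t)_k=t(t+1)\cdots(t+k-1)$. For even $p$ it is due to Burbea \cite{Bur}: one expands $f^{p/2}$ and applies the Cauchy--Schwarz inequality. This argument works on every bounded symmetric domain. Its counterpart for convolutions underlies Foschi's theorem, and the dependence on even exponents is a well-known obstacle in sharp restriction theory; see the survey \cite{NOT}. Llinares' proof of \eqref{disc} for all $p$ relies on Kulikov's theorem \cite{Kul}, and hence on the isoperimetric inequality in the hyperbolic plane. To our knowledge, in dimension greater than one the sharp inequality was known only for even $p$.

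Let $D\subset\C^d$ be an irreducible bounded symmetric domain in its circled realization, with rank $r$ and characteristic multiplicities $a,b$. Denote by $S$ its Shilov boundary, by $\sigma$ the invariant probability measure on $S$, and by $h(z,w)$ the Jordan triple determinant. For example, $h(z,w)=\det(I-zw^*)$ on the domains of rectangular and of symmetric matrices. We set
\begin{equation}\label{param}
\theta=\frac a2,\qquad \mu=\frac dr=(r-1)\theta+b+1.
\end{equation}
The kernel $h(z,w)^{-\nu}$ is positive semidefinite exactly when $\nu$ lies in the \emph{Wallach set}
\[
W=\{0,\theta,\dots,(r-1)\theta\}\cup\big((r-1)\theta,\infty\big).
\]
For $\nu\in W$, let $\HH_\nu$ be the Hilbert space of holomorphic functions on $D$ with this reproducing kernel. The space $\HH_\mu$ is the Hardy space $H^2$. For $\nu<\mu$ one obtains smaller spaces of Dirichlet type, and at the discrete points of $W$ their elements satisfy systems of differential equations.

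Our main result is the following.

\begin{theorem}\label{main}
Suppose that
\begin{equation}\label{hyp}
a\leqslant 2b+2.
\end{equation}
Let $\nu\in W$ with $0<\nu<\mu$, and denote $p=2\mu/\nu$. Then for every $f\in\HH_\nu$,
\begin{equation}\label{sharp}
\left(\int_S|f|^p\,d\sigma\right)^{1/p}\leqslant\|f\|_{\HH_\nu}.
\end{equation}
Equality holds if and only if $f(z)=C\,h(z,w)^{-\nu}$ for some $C\in\C$ and $w\in D$.
\end{theorem}

\begin{remark}\label{range}
Condition \eqref{hyp} holds for the following domains:
\begin{center}
\begin{tabular}{lcc}
 & $a$ & $b$\\ \hline
$r\times n$ matrices, $1\leqslant r\leqslant n$ & $2$ & $n-r$\\
symmetric $r\times r$ matrices & $1$ & $0$\\
skew-symmetric matrices of order $2r+1$ & $4$ & $2$\\
the exceptional domain of dimension $16$ & $6$ & $4$
\end{tabular}
\end{center}
This list contains every irreducible domain which is not of tube type. We do not settle the remaining cases, namely the Lie balls of dimension at least five, the skew-symmetric matrices of even order at least six, and the exceptional domain of dimension $27$; see Remark \ref{fail}.
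\end{remark}

In rank one, $W=[0,\infty)$, so every exponent $p>2$ occurs. We obtain the analogue of \eqref{disc} on the ball.

\begin{corollary}\label{ball}
Let $n\geqslant1$ and $p>2$. If $f=\sum_\alpha c_\alpha z^\alpha$ is holomorphic on the unit ball of $\C^n$, then
\[
\|f\|_{H^p}^2\leqslant\sum_\alpha\frac{\alpha!}{(2n/p)_{|\alpha|}}|c_\alpha|^2.
\]
When the right side is finite, equality holds if and only if $f(z)=C(1-\langle z,w\rangle)^{-2n/p}$ with $C\in\C$ and $|w|<1$.
\end{corollary}

Our application concerns the Fourier transform. Let $V$ be the space of Hermitian $r\times r$ matrices over $\F=\R$ or $\C$, with the inner product $\tr(x\xi)$ and the associated Lebesgue measure. Denote $a=\dim_\R\F$ and $d=\dim_\R V$, and define $\theta,\mu,W$ as above with $b=0$. Let $\Omega\subset V$ be the cone of positive definite matrices. For $\nu\in W$, the \emph{Riesz measure} $R_\nu$ is the positive measure on $\overline\Omega$ determined by
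\begin{equation}\label{riesz}
\int e^{-\tr(y\xi)}\,dR_\nu(\xi)=(\det y)^{-\nu},\qquad y\in\Omega;
\end{equation}
see \cite[Chapter VII]{FK94}. If $\nu=k\theta$ with $1\leqslant k\leqslant r-1$, then $R_\nu$ is the image of $\pi^{-ark/2}dX$ under the map $\F^{r\times k}\ni X\mapsto XX^*$. It is therefore carried by the positive semidefinite matrices of rank $k$. For $F\in L^2(R_\nu)$, we define the tempered distribution
\[
\EE F(x)=\int e^{i\tr(x\xi)}F(\xi)\,dR_\nu(\xi),\qquad x\in V.
\]

\begin{theorem}\label{ext}
Let $\nu\in W$ with $0<\nu<\mu$, and denote $p=2\mu/\nu$. Then for every $F\in L^2(R_\nu)$,
\begin{equation}\label{extineq}
\int_V|\EE F|^p\,dx\leqslant\frac{(2\pi)^{(d+r)/2}}{\prod_{j=0}^{r-1}\Gamma(1+j\theta)}\left(\int|F|^2\,dR_\nu\right)^{p/2}.
\end{equation}
Equality holds if and only if $F(\xi)=Ce^{-\tr(A\xi)}$ for some $C\in\C$ and $A\in\Omega+iV$. In particular, this applies to the cone of matrices of rank $k$, $1\leqslant k\leqslant r-1$, with
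\[
p=\frac{2(r+1)}k\quad\text{if }\F=\R,\qquad p=\frac{2r}k\quad\text{if }\F=\C.
\]
\end{theorem}

\begin{remark}
When $k=r-1$, the cone is a hypersurface and \eqref{extineq} is a Strichartz inequality for the hyperbolic equation $\det(\partial/\partial x)u=0$. For $r=2$ it reduces to the two cone inequalities of \cite{Fos}, with $p=6$ and $p=4$. The first cases with $p$ not even are $p=3$ for complex $3\times3$ matrices and $p=10/3$ for real $4\times4$ matrices.
\end{remark}

The proof of Theorem \ref{main} uses the method of Frank and Lieb \cite{FL}: one normalizes the center of mass of a maximizer and tests the second variation with the coordinate functions. There are three steps. First, at the discrete points of $W$ the space $\HH_\nu$ is not stable under multiplication by the coordinates. We therefore multiply $|f|^{p-2}f$ instead of $f$, and use a combination of $z_j$ and $\bar z_j$ adapted to complex-valued functions. Second, we discard the non-holomorphic part of $|f|^{p-2}f$ and evaluate the rest by the Pieri formula. The resulting sum collapses to a product which does not involve $\nu$, and \eqref{hyp} says that its factors are nonnegative. Third, following Hang and Wang \cite{HW}, we approach $p$ through subcritical exponents, for which maximizers exist and are automatically centered. Thus no compactness theory is needed at the critical exponent.

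The paper is arranged as follows.

Section \ref{prelim} collects the facts about bounded symmetric domains that we use. In Section \ref{nonsharp}, we prove \eqref{sharp} with a non-sharp constant. Section \ref{mult} contains the estimates for the coordinate multipliers. We prove Theorem \ref{main} in Section \ref{proofmain} and Theorem \ref{ext} in Section \ref{fourier}.

\section{Preliminaries}\label{prelim}
The material in this section is classical; see \cite{Loos,FK90,FK94}. Condition \eqref{hyp} is not needed here.

\subsection{Bounded symmetric domains}
The domain $D$ is the open unit ball of a norm $\|\cdot\|$ on $\C^d$. Let $K$ be the identity component of its group of linear automorphisms. It contains the rotations $z\mapsto e^{it}z$ and acts transitively on $S$. We fix the $K$-invariant Hermitian product $\langle\cdot,\cdot\rangle$, and orthonormal coordinates for it, so that
\begin{equation}\label{sumz}
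\sum_{j=1}^d|z_j|^2=r,\qquad z\in S.
\end{equation}
We write $\|\cdot\|_q$ for the norm of $L^q(S)=L^q(S,\sigma)$, and $q'$ for the conjugate exponent.

The function $h(z,w)=\overline{h(w,z)}$ is a polynomial in $(z,\bar w)$. It is the sum of $1-\langle z,w\rangle$ and of terms of bidegree $(j,j)$ with $2\leqslant j\leqslant r$. It has no zeros on $\overline D\times D$, and $0<h(w,w)\leqslant1-\|w\|^2$ on $D$. Factoring the polynomial $\zeta\mapsto h(\zeta z,w)=h(z,\bar\zeta w)$, we get
\begin{equation}\label{factor}
h(\zeta z,w)=\prod_{i=1}^r(1-\zeta\lambda_i),\qquad|\lambda_i|\leqslant\|w\|,\qquad z\in\overline D,\ w\in D.
\end{equation}
Powers of $h$ are defined by the branch of $\log h$ which vanishes at the origin. By \eqref{factor}, $|\im\log h|\leqslant r\pi/2$.

For $w\in D$, let $\varphi_w$ be the geodesic symmetry which exchanges $0$ and $w$. It is an involutive automorphism of $D$, extends holomorphically across $\partial D$, and preserves $S$. Moreover,
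\begin{equation}\label{trans}
h(\varphi_w(z),\varphi_w(z'))=\frac{h(w,w)h(z,z')}{h(z,w)h(w,z')}.
\end{equation}
Its Jacobian on $S$ is the Poisson kernel; that is,
\begin{equation}\label{jac}
\int_S(u\circ\varphi_w)P_w\,d\sigma=\int_Su\,d\sigma,\qquad P_w(z)=\frac{h(w,w)^\mu}{|h(z,w)|^{2\mu}}.
\end{equation}
It follows from \eqref{trans} that
\begin{equation}\label{cocycle}
P_{\varphi_w(w')}=P_w\cdot(P_{w'}\circ\varphi_w),\qquad P_w\circ\varphi_w=P_w^{-1}.
\end{equation}
We also have, uniformly for $z\in S$,
\begin{equation}\label{taylor}
P_w(z)=1+2\mu\re\langle z,w\rangle+O(|w|^2)\qquad\text{as }w\to0.
\end{equation}

\subsection{The Faraut--Kor\'anyi expansion and the spaces $\HH_\nu$}
A \emph{partition} is an $r$-tuple of integers $m_1\geqslant\dots\geqslant m_r\geqslant0$. We denote
\[
|m|=\sum_{i=1}^rm_i,\qquad x_i=m_i-(i-1)\theta,\qquad(\lambda)_m=\prod_{i=1}^r\big(\lambda-(i-1)\theta\big)_{m_i}.
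\]
Let $\|\cdot\|_{\mathcal F}$ be the Fock norm on polynomials. It is determined by $\|1\|_{\mathcal F}=1$ and the requirement that $\partial_j$ be the adjoint of multiplication by $z_j$.

\begin{theorem}[{\cite[Sections 2, 3 and 5]{FK90}}]\label{FK}
The space of holomorphic polynomials is the direct sum of pairwise inequivalent irreducible $K$-modules $\PP_m$, indexed by partitions, with the following properties.
\begin{enumerate}
\item The elements of $\PP_m$ are homogeneous of degree $|m|$. Those fixed by the stabilizer in $K$ of a given point of $S$ form a one-dimensional space.
\item For $u\in\PP_m$, we have $\|u\|_{\mathcal F}^2=(\mu)_m\|u\|_2^2$.
\item If $Z_m$ is the reproducing kernel of $\PP_m\subset L^2(S)$, then for every $\lambda\in\C$,
\[
h(z,w)^{-\lambda}=\sum_m\frac{(\lambda)_m}{(\mu)_m}Z_m(z,w)
\]
locally uniformly on $D\times D$. For $\lambda\in W$ all the coefficients are nonnegative.
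\end{enumerate}
\end{theorem}

By (1) and Frobenius reciprocity, each $\PP_m$ occurs exactly once in $L^2(S)$. For $g\in L^1(S)$, we denote by $g_m=\int_SZ_m(\cdot,w)g(w)\,d\sigma(w)$ its component in $\PP_m$.

From now on we fix $\nu\in W$ with $0<\nu<\mu$, and put $p=2\mu/\nu$ and $\kappa_m=(\nu)_m/(\mu)_m\geqslant0$. Let $e_1,\dots,e_r$ be the standard basis of $\mathbb Z^r$. If $m$ and $m+e_i$ are partitions, then
\begin{equation}\label{ratio}
\kappa_{m+e_i}=\frac{\nu+x_i}{\mu+x_i}\,\kappa_m\leqslant\kappa_m.
\end{equation}
Hence $\kappa_m\leqslant(\nu)_{m_1}/(\mu)_{m_1}\leqslant1$, and $\kappa_m\to0$ as $|m|\to\infty$. By (3), $\HH_\nu$ consists of the sums $f=\sum_{\kappa_m>0}f_m$ for which
\[
\|f\|_{\HH_\nu}^2=\sum_{\kappa_m>0}\kappa_m^{-1}\|f_m\|_2^2<\infty.
\]
The series $\sum f_m$ converges in $L^2(S)$ to the boundary function of $f$, which we also denote by $f$. The embedding $\HH_\nu\hookrightarrow L^2(S)$ is compact.

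By \eqref{trans}, the formula
\[
U_wf(z)=h(w,w)^{\nu/2}\,h(z,w)^{-\nu}f(\varphi_w(z))
\]
defines a unitary involution of $\HH_\nu$. On $S$ we have
\begin{equation}\label{Uw}
|U_wf|=P_w^{1/p}\,|f\circ\varphi_w|.
\end{equation}
This is clear for polynomials and follows in general by density. In particular, $U_w$ preserves both sides of \eqref{sharp}.

\subsection{The Pieri formula}
Denote $N_m=\dim\PP_m$. For $w\in S$, the function $Z_m(\cdot,w)/N_m$ is the spherical polynomial of type $m$ which equals $1$ at $w$. The spherical polynomials satisfy the following recurrence, which is the Pieri rule for Jack polynomials with parameter $1/\theta$.

\begin{theorem}[{\cite{Zha,AZ}}]\label{pieri}
For $z\in\C^d$ and $w\in S$,
\[
\langle z,w\rangle\frac{Z_m(z,w)}{N_m}=\sum_{i=1}^rc_i(m)\frac{Z_{m+e_i}(z,w)}{N_{m+e_i}},\qquad c_i(m)=\prod_{l\neq i}\frac{x_i-x_l+\theta}{x_i-x_l}.
\]
If $m+e_i$ is not a partition, then $c_i(m)=0$ and the term is omitted.
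\end{theorem}

The formula is the same whether or not $D$ is of tube type. Indeed, both sides depend only on the projection of $z$ to the span of the maximal subdomain of tube type determined by $w$.

\section{Non-sharp embeddings}\label{nonsharp}
In this section, we show that $\HH_\nu$ embeds into $L^p(S)$. The argument is the complex interpolation familiar from restriction theory \cite{Str}. For $g\in L^1(S)$, we define
\begin{equation}\label{star}
\|g\|_*^2=\sum_m\kappa_m\|g_m\|_2^2\in[0,\infty].
\end{equation}

\begin{lemma}\label{bounded}
There is a constant $C_0$ such that
\[
\|g\|_*\leqslant C_0\|g\|_{p'},\qquad\|f\|_p\leqslant C_0\|f\|_{\HH_\nu}
\]
for all $g\in L^{p'}(S)$ and $f\in\HH_\nu$. Moreover,
\begin{equation}\label{dual}
\|g\|_*=\sup\left\{\re\int_Sg\bar v\,d\sigma;\ v\in\HH_\nu,\ \|v\|_{\HH_\nu}\leqslant1\right\}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $0<\rho<1$ and consider the analytic family of operators
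\[
T_\lambda g(z)=\int_Sh(z,\rho w)^{-\lambda}g(w)\,d\sigma(w)=\sum_m\rho^{|m|}\frac{(\lambda)_m}{(\mu)_m}g_m(z),\qquad z\in S.
\]
On the strip $0\leqslant\re\lambda\leqslant\mu$, the kernel is bounded by $C_\rho e^{r\pi|\im\lambda|/2}$. For $y\in\R$, the bound on $\im\log h$ gives
\[
\|T_{iy}\|_{L^1\to L^\infty}\leqslant e^{r\pi|y|/2}.
\]
Since $\mu-(i-1)\theta\geqslant1$ for $1\leqslant i\leqslant r$, we also have
\[
\|T_{\mu+iy}\|_{L^2\to L^2}\leqslant\sup_m\frac{|(\mu+iy)_m|}{(\mu)_m}\leqslant\prod_{l=1}^\infty\Big(1+\frac{y^2}{l^2}\Big)^{r/2}\leqslant e^{r\pi|y|/2}.
\]
As $\nu/\mu=2/p$, Stein's interpolation theorem \cite{Ste} shows that $\|T_\nu\|_{L^{p'}\to L^p}\leqslant C_0^2$, with $C_0$ independent of $\rho$. Pairing $T_\nu g$ with $g$ and letting $\rho\to1$, we obtain the first inequality.

If $f\in\HH_\nu$ is a polynomial, then $|\int_Sg\bar f\,d\sigma|\leqslant\|g\|_*\|f\|_{\HH_\nu}$ by the Cauchy--Schwarz inequality. The second inequality follows by duality and density. Finally, \eqref{dual} holds because $\int_Sg\bar v\,d\sigma$ is the inner product in $\HH_\nu$ of $\sum\kappa_mg_m$ with $v$.
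\end{proof}

\section{Estimates for the coordinate multipliers}\label{mult}
For $g\in L^{p'}(S)$, we denote
\[
Q_+(g)=\sum_{j=1}^d\|z_jg\|_*^2,\qquad Q_-(g)=\sum_{j=1}^d\|\bar z_jg\|_*^2.
\]
The next proposition is the only place where \eqref{hyp} is used.

\begin{proposition}\label{lower}
Suppose that \eqref{hyp} holds. Then for every $g\in L^{p'}(S)$,
\begin{align}
Q_+(g)&\geqslant\frac{2r}p\,\|g\|_*^2,\label{plus}\\
Q_-(g)&\geqslant\frac1\mu\left(\|g\|_*^2-\Big|\int_Sg\,d\sigma\Big|^2\right).\label{minus}
\end{align}
\end{proposition}

The proof needs two lemmas. The first is a restatement of the Pieri formula; compare \cite{AZ}.

\begin{lemma}\label{raise}
Let $u\in\PP_m$. Then $z_ju\in\bigoplus_i\PP_{m+e_i}$, and
\[
\sum_{j=1}^d\|(z_ju)_{m+e_i}\|_2^2=c_i(m)\|u\|_2^2.
\]
Moreover, $\sum_ic_i(m)=r$ and, as rational functions of $t$,
\begin{equation}\label{product}
\theta\sum_{i=1}^r\frac{c_i(m)}{t+x_i}=1-\prod_{i=1}^r\Big(1-\frac\theta{t+x_i}\Big).
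\end{equation}
\end{lemma}

\begin{proof}
Let $n$ be any partition. The Hermitian form $u\mapsto\sum_j\|(z_ju)_n\|_2^2$ on $\PP_m$ is $K$-invariant, so by Schur's lemma it equals $c\|u\|_2^2$ for some constant $c$. Summing over an orthonormal basis of $\PP_m$ gives
\[
cN_m=\int_S\int_S\langle z,w\rangle Z_m(z,w)\overline{Z_n(z,w)}\,d\sigma(z)\,d\sigma(w).
\]
The kernels $Z_n$ are mutually orthogonal, and $\iint|Z_n|^2=N_n$. By Theorem \ref{pieri}, $c=c_i(m)$ if $n=m+e_i$, and $c=0$ if $n$ is not of this form.

The numbers $x_i$ are distinct. Both sides of \eqref{product} vanish at infinity and have at most simple poles, located at the points $-x_i$, with residues $\theta c_i(m)$. Hence they agree. Comparing the coefficients of $1/t$ at infinity yields $\sum_ic_i(m)=r$.
\end{proof}

\begin{lemma}\label{low}
Let $u\in\PP_m$ with $m\neq0$, and let $\Pi$ be the orthogonal projection of $L^2(S)$ onto $H^2$. Then $\Pi(\bar z_ju)\in\bigoplus_i\PP_{m-e_i}$, and
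\[
\sum_{j=1}^d\|\Pi(\bar z_ju)\|_2^2\geqslant\frac1\mu\|u\|_2^2.
\]
\end{lemma}

\begin{proof}
The maps $u\mapsto\Pi(\bar z_ju)$ and $\partial_j$ are the adjoints of multiplication by $z_j$ for the Hardy and Fock inner products, respectively. The spaces $\PP_n$ are orthogonal for both. By Lemma \ref{raise}, both maps send $\PP_m$ into $\bigoplus_i\PP_{m-e_i}$.

Euler's identity $\sum_jz_j\partial_ju=|m|u$ gives $\sum_j\|\partial_ju\|_{\mathcal F}^2=|m|\,\|u\|_{\mathcal F}^2$. If $m-e_i$ is a partition, then
\[
\frac{(\mu)_m}{(\mu)_{m-e_i}}=\mu+x_i-1\leqslant\mu+|m|-1\leqslant\mu|m|.
\]
Hence $\sum_j\|\partial_ju\|_2^2\leqslant\mu|m|^2\|u\|_2^2$ by Theorem \ref{FK}(2). Using Euler's identity again, we obtain
\[
|m|\,\|u\|_2^2=\sum_j\int_S\Pi(\bar z_ju)\,\overline{\partial_ju}\,d\sigma\leqslant\sqrt\mu\,|m|\,\|u\|_2\Big(\sum_j\|\Pi(\bar z_ju)\|_2^2\Big)^{1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
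By Lemma \ref{bounded}, all terms in \eqref{plus} and \eqref{minus} are continuous on $L^{p'}(S)$. We may therefore assume that $g\in L^2(S)$.

On $L^2(S)$, the Hermitian forms $Q_\pm$ are bounded, nonnegative and $K$-invariant. Since each $\PP_m$ occurs only once in $L^2(S)$, the operators representing $Q_\pm$ preserve every $\PP_m$, and hence also $(H^2)^\perp$. It follows that
\begin{equation}\label{diag}
Q_\pm(g)=\sum_mQ_\pm(g_m)+Q_\pm(g-\Pi g)\geqslant\sum_mQ_\pm(g_m).
\end{equation}

By Lemma \ref{raise} and \eqref{ratio},
\begin{equation}\label{Qplus}
\begin{split}
Q_+(g_m)&=\sum_ic_i(m)\kappa_{m+e_i}\|g_m\|_2^2\\
&=\Big(r-(\mu-\nu)\sum_i\frac{c_i(m)}{\mu+x_i}\Big)\kappa_m\|g_m\|_2^2.
\end{split}
\end{equation}
By \eqref{param} and \eqref{hyp}, we have
\[
\mu+x_i\geqslant\mu-(i-1)\theta\geqslant b+1\geqslant\theta.
\]
Thus the factors below are nonnegative, and each is smallest when $m_i=0$:
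\begin{equation}\label{mono}
\prod_{i=1}^r\Big(1-\frac\theta{\mu+x_i}\Big)\geqslant\prod_{i=1}^r\frac{\mu-i\theta}{\mu-(i-1)\theta}=1-\frac{r\theta}\mu.
\end{equation}
Together with \eqref{product} at $t=\mu$, this gives $\sum_ic_i(m)/(\mu+x_i)\leqslant r/\mu$. Hence the bracket in \eqref{Qplus} is at least $r\nu/\mu=2r/p$, and \eqref{plus} follows from \eqref{diag}.

For $m\neq0$, Lemma \ref{low} and the inequality $\kappa_{m-e_i}\geqslant\kappa_m$ give
\[
Q_-(g_m)\geqslant\mu^{-1}\kappa_m\|g_m\|_2^2.
\]
Since $\kappa_0=1$ and $g_0=\int_Sg\,d\sigma$, summing over $m\neq0$ yields \eqref{minus}.
\end{proof}

\begin{remark}\label{fail}
The domains excluded in Remark \ref{range} have $r\geqslant2$, $b=0$ and $\theta>1$. For them the last factor in \eqref{mono} is negative when $m_r=0$, and \eqref{plus} fails already for linear $g$. This limits our proof and does not show that \eqref{sharp} is false.
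\end{remark}

\section{Sharp embeddings}\label{proofmain}
In this section, we assume \eqref{hyp} and prove Theorem \ref{main}. For $2<q\leqslant p$, we denote
\[
C_q=\sup\left\{\|f\|_q;\ f\in\HH_\nu,\ \|f\|_{\HH_\nu}=1\right\}.
\]
Then $1\leqslant C_q\leqslant C_0$. A \emph{maximizer} of $C_q$ is a unit vector at which the supremum is attained. We say that it is \emph{balanced} if
\begin{equation}\label{balanced}
\int_Sz_j|f|^q\,d\sigma=0,\qquad j=1,\dots,d.
\end{equation}
The theorem follows from the next two results.

\begin{proposition}\label{center}
If $2<q<p$, then $C_q$ has a balanced maximizer. If $f$ is a maximizer of $C_p$, then there is a $w\in D$ such that $U_wf$ is a balanced maximizer of $C_p$.
\end{proposition}

\begin{proposition}\label{close}
Let $2<q\leqslant p$, and let $f$ be a balanced maximizer of $C_q$. Then
\begin{equation}\label{closeineq}
\|f-f(0)\|_{\HH_\nu}^2\leqslant\frac{2dq\,(p-q)}{p\,(q-2)^2}.
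\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{center}]
Let $q<p$. The embedding of $\HH_\nu$ is compact into $L^2(S)$ and bounded into $L^p(S)$. By H\"older's inequality it is compact into $L^q(S)$, so a maximizer $f$ exists. By \eqref{Uw}, \eqref{cocycle} and \eqref{jac},
\[
\int_S|U_wf|^q\,d\sigma=\int_S|f|^qP_w^{1-q/p}\,d\sigma.
\]
Since $U_w$ is unitary, this function of $w$ has a maximum at $w=0$. As $1-q/p\neq0$, the expansion \eqref{taylor} gives \eqref{balanced}.

Now let $f$ be a maximizer of $C_p$. Put $\varrho=|f|^p/\|f\|_p^p$ and
\[
\Lambda(w)=\int_S\varrho\log P_w\,d\sigma,\qquad w\in D.
\]
We claim that $\Lambda(w)\to-\infty$ as $\epsilon=1-\|w\|\to0$. Let $L_w(z)=\log(2^r/|h(z,w)|)$. By \eqref{factor} and the invariance of $\sigma$ under $z\mapsto e^{it}z$,
\[
0\leqslant L_w\leqslant r\log\frac2\epsilon,\qquad\int_SL_w\,d\sigma=r\log2.
\]
Choose $T$ such that $\int_{\{\varrho>T\}}\varrho\,d\sigma\leqslant1/(4r)$. Since $h(w,w)\leqslant2\epsilon$, we obtain
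\[
\frac{\Lambda(w)}\mu\leqslant\log h(w,w)+2\int_S\varrho L_w\,d\sigma\leqslant\log(2\epsilon)+2Tr\log2+\frac12\log\frac2\epsilon,
\]
which proves the claim.

Thus $\Lambda$ attains its maximum at some $w\in D$. By \eqref{cocycle}, \eqref{jac} and \eqref{Uw}, for all $w'\in D$,
\[
0\geqslant\Lambda(\varphi_w(w'))-\Lambda(w)=\|f\|_p^{-p}\int_S|U_wf|^p\log P_{w'}\,d\sigma.
\]
Expanding at $w'=0$ by \eqref{taylor} shows that the maximizer $U_wf$ is balanced.
\end{proof}

We now turn to the second variation.

\begin{proof}[Proof of Proposition \ref{close}]
Denote
\[
g=C_q^{-q}|f|^{q-2}f\in L^{q'}(S)\subset L^{p'}(S),
\]
and let $\E$ denote integration against the probability measure $C_q^{-q}|f|^q\,d\sigma$. Let $v\in\HH_\nu$ be orthogonal to $f$. On the set where $f\neq0$, write $v/f=X+iY$ with $X,Y$ real. For all $t\in\R$,
\[
\int_S|f+tv|^q\,d\sigma\leqslant C_q^q\big(1+t^2\|v\|_{\HH_\nu}^2\big)^{q/2},
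\]
with equality at $t=0$. Since $q>2$ and $f,v\in L^q(S)$, we may differentiate twice under the integral sign, and the set where $f=0$ does not contribute at $t=0$. We obtain $\E X=0$ and
\begin{equation}\label{second}
\E\big[(q-1)X^2+Y^2\big]\leqslant\|v\|_{\HH_\nu}^2.
\end{equation}
Replacing $v$ by $iv$ gives $\E Y=0$ as well. Hence $\int_Sg\bar v\,d\sigma=0$ for all $v\perp f$, while $\int_Sg\bar f\,d\sigma=1$. Therefore $\int_Sg\bar v\,d\sigma=\langle f,v\rangle_{\HH_\nu}$ for every $v\in\HH_\nu$. Using \eqref{dual}, and then taking $v=1$, we get
\begin{equation}\label{EL}
\|g\|_*=1,\qquad\int_Sg\,d\sigma=f(0).
\end{equation}

Next, let $\psi$ be a bounded complex function on $S$ with $\E\psi=0$. Then $\int_S\psi g\bar f\,d\sigma=0$, so in computing $\|\psi g\|_*$ by \eqref{dual} we may restrict to $v\perp f$. For such $v$,
\[
\re\int_S\psi g\bar v\,d\sigma=\E\big[X\re\psi+Y\im\psi\big].
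\]
The Cauchy--Schwarz inequality and \eqref{second} now yield
\begin{equation}\label{dualsecond}
\|\psi g\|_*^2\leqslant\E\left[\frac{(\re\psi)^2}{q-1}+(\im\psi)^2\right].
\end{equation}
By \eqref{balanced}, we may apply \eqref{dualsecond} to
\[
\psi=(q-1)\re\zeta+i\im\zeta=\frac q2\,\zeta+\frac{q-2}2\,\bar\zeta
\]
with $\zeta=z_j$ and with $\zeta=iz_j$. We add the two inequalities. Since $\|\cdot\|_*$ satisfies the parallelogram law, the mixed terms cancel and
\[
\frac{q^2}2\|z_jg\|_*^2+\frac{(q-2)^2}2\|\bar z_jg\|_*^2\leqslant q\,\E|z_j|^2.
\]
Summing over $j$ and using \eqref{sumz}, we obtain
\[
q^2Q_+(g)+(q-2)^2Q_-(g)\leqslant2qr.
\]
Combining this with Proposition \ref{lower} and \eqref{EL} gives
\[
\frac{2rq^2}p+\frac{(q-2)^2}\mu\big(1-|f(0)|^2\big)\leqslant2qr.
\]
This is \eqref{closeineq}, because $r\mu=d$ and $1-|f(0)|^2=\|f-f(0)\|_{\HH_\nu}^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
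For $2<q<p$, let $f^{(q)}$ be a balanced maximizer of $C_q$. By Lemma \ref{bounded},
\[
C_q\leqslant|f^{(q)}(0)|+\|f^{(q)}-f^{(q)}(0)\|_p\leqslant1+C_0\|f^{(q)}-f^{(q)}(0)\|_{\HH_\nu}.
\]
Proposition \ref{close} shows that $C_q\to1$ as $q\to p$. Hence for every $f\in\HH_\nu$,
\[
\|f\|_p=\lim_{q\uparrow p}\|f\|_q\leqslant\|f\|_{\HH_\nu},
\]
which is \eqref{sharp}.

Equality holds for the constants, and therefore for the multiples of $U_w1$. These are exactly the functions $C\,h(\cdot,w)^{-\nu}$. Conversely, suppose that equality holds for a unit vector $f$. By Proposition \ref{center}, some $U_wf$ is a balanced maximizer of $C_p$. By Proposition \ref{close} with $q=p$, it is constant. Since $U_w$ is an involution, $f$ is a multiple of $U_w1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ball}]
The ball is the domain of $1\times n$ matrices, so $\mu=n$ and \eqref{hyp} holds. We apply Theorem \ref{main} with $\nu=2n/p$. The norm of $\HH_\nu$ is read off from the expansion
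\[
(1-\langle z,w\rangle)^{-\nu}=\sum_\alpha\frac{(\nu)_{|\alpha|}}{\alpha!}z^\alpha\bar w^\alpha.\qedhere
\]
\end{proof}

\section{Sharp Fourier extension inequalities}\label{fourier}
In this section, we transfer Theorem \ref{main} to the tube $V+i\Omega$ by the Cayley transform. The realization of $\HH_\nu$ on $L^2(R_\nu)$ goes back to Vergne and Rossi \cite{VR}.

\begin{proof}[Proof of Theorem \ref{ext}]
Let $D$ be the unit ball of $V+iV$ for the operator norm. This is the domain of symmetric matrices if $\F=\R$, and of square matrices if $\F=\C$. It satisfies \eqref{hyp}, and $h(z,w)=\det(I-zw^*)$. The Cayley transform $\mathcal C(z)=i(I+z)(I-z)^{-1}$ maps $D$ biholomorphically onto $V+i\Omega$, and
\begin{equation}\label{cayley}
\frac{\mathcal C(z)-\mathcal C(w)^*}i=2(I-z)^{-1}(I-zw^*)(I-w^*)^{-1}.
\end{equation}
It maps a subset of full measure of $S$ bijectively onto $V$. By \cite[Chapter X]{FK94}, it carries $\sigma$ to the measure
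\[
J^{-1}\det(I+x^2)^{-\mu}\,dx,\qquad J=\int_V\det(I+x^2)^{-\mu}\,dx.
\]

For $F\in L^2(R_\nu)$, the integral defining $\EE F$ converges absolutely at the points of $V+i\Omega$. The resulting holomorphic function determines $F$. By \eqref{riesz}, $\EE$ is thus a unitary map from $L^2(R_\nu)$ onto the Hilbert space with reproducing kernel $\det((\zeta-\omega^*)/i)^{-\nu}$. In view of \eqref{cayley}, the formula
\[
f(z)=2^{r\nu/2}\det(I-z)^{-\nu}\,\EE F(\mathcal C(z))
\]
defines a unitary map $F\mapsto f$ from $L^2(R_\nu)$ onto $\HH_\nu$. Under this map, the multiples of the exponentials $e^{-\tr(A\xi)}$, $A\in\Omega+iV$, correspond to the multiples of the kernels $h(\cdot,w)^{-\nu}$, $w\in D$.

Suppose first that $F$ is a finite linear combination of such exponentials. Then $f$ and $\EE F$ are continuous up to the boundary. If $z\in S$ and $x=\mathcal C(z)$, then $I-z=2(I-ix)^{-1}$. Since $p\nu=2\mu$ and $r\mu=d$, we find that
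\[
|f(z)|^p=2^{-d}\det(I+x^2)^\mu\,|\EE F(x)|^p.
\]
Consequently,
\begin{equation}\label{iso}
\int_V|\EE F|^p\,dx=2^dJ\int_S|f|^p\,d\sigma.
\end{equation}
Such $F$ are dense in $L^2(R_\nu)$, and $\EE$ is continuous from $L^2(R_\nu)$ to the tempered distributions. Hence, by Lemma \ref{bounded}, \eqref{iso} holds for all $F\in L^2(R_\nu)$. Theorem \ref{main} now gives \eqref{extineq} with the constant $2^dJ$, together with the cases of equality.

It remains to evaluate $J$. By \cite[Chapter VII]{FK94}, we have $dR_\mu=\gamma^{-1}1_\Omega\,d\xi$, where
\[
\gamma=\int_\Omega e^{-\tr\xi}\,d\xi=(2\pi)^{(d-r)/2}\prod_{j=0}^{r-1}\Gamma(1+j\theta).
\]
Thus $\det(I-ix)^{-\mu}=\gamma^{-1}\int_\Omega e^{i\tr(x\xi)-\tr\xi}\,d\xi$. Plancherel's theorem yields
\[
J=(2\pi)^d\gamma^{-2}\int_\Omega e^{-2\tr\xi}\,d\xi=(2\pi)^d\,2^{-d}\gamma^{-1}.
\]
Therefore $2^dJ=(2\pi)^d/\gamma$, which is the constant in \eqref{extineq}.
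\end{proof}

\end{document}
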